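\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\R{{\mathbb R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Dynamical coherence is neither closed nor open}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-dynamically coherent partially hyperbolic diffeomorphism of a $3$-manifold that is a limit of coherent ones. This answers a question of Potrie. We also construct a coherent diffeomorphism of a $4$-manifold whose center foliation is destroyed by arbitrarily small perturbations. The persistence problem for such foliations goes back to \cite{hps}.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed manifold $M$. It is called {\em partially hyperbolic} when $Df$ preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ and, in some Riemannian metric, unit vectors $v^\sigma\in E^\sigma_x$ always satisfy
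\begin{equation}\label{ph}
\|Df\,v^s\|<\|Df\,v^c\|<\|Df\,v^u\|,\qquad \|Df\,v^s\|<1<\|Df\,v^u\|.
\end{equation}
It is {\em dynamically coherent} when $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations. Intersecting these gives a {\em center foliation}. Throughout, foliations are continuous and have $C^1$ leaves.

F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures \cite{hhu} discovered that coherence can fail even if $E^c$ is a line field. Volume preserving examples in dimension three were later found by C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie \cite{bghp}; see also \cite{bffp}. These examples fill open sets. Our subject is the passage from coherence to non-coherence. The basic result about it is the following.

\begin{theorem}[Hirsch, Pugh, Shub \cite{hps}; see also \cite{psw}]\label{teo.hps}
If $f$ is dynamically coherent and its center foliation is plaque expansive, then every diffeomorphism $C^1$-close to $f$ is dynamically coherent.
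\end{theorem}

Plaque expansiveness means that two sufficiently close pseudo-orbits, with small jumps along center plaques, lie in the same plaques. Theorem \ref{teo.hps} leaves open whether coherence alone persists. In several settings coherence is known to hold on entire connected components of partially hyperbolic diffeomorphisms. T. Fisher, Potrie and M. Sambarino \cite{fps} proved this for the components of linear Anosov automorphisms of tori, and S. Martinchich \cite{mar} for those of discretized Anosov flows. In his ICM address, while discussing $3$-manifolds, Potrie raised the general problem.

\begin{question}[\cite{pot}]\label{q.potrie}
Can a connected component of partially hyperbolic diffeomorphisms contain both a coherent and a non-coherent diffeomorphism?
\end{question}

We show that it can, and that the transition occurs in both possible ways. First, coherence is not closed.

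\begin{theorem}\label{teo.closed}
There is a $C^\infty$ family $(f_s)_{|s|<s_0}$ of partially hyperbolic diffeomorphisms of a closed $3$-manifold such that
\begin{enumerate}
\item for $s>0$, $f_s$ is dynamically coherent;
\item for $s\le0$, no foliation is tangent to $E^c$ or to $E^{cs}$.
\end{enumerate}
\end{theorem}

Second, coherence is not open. Say that a bundle is {\em uniquely integrable} if it is tangent to a foliation and every curve tangent to it lies in a leaf.

\begin{theorem}\label{teo.open}
There are a closed $4$-manifold $N$, a $C^\infty$ family $(F_\epsilon)_{|\epsilon|<\epsilon_0}$ of volume preserving partially hyperbolic diffeomorphisms of $N$, and a $C^1$-open set $\mathcal V$ of partially hyperbolic diffeomorphisms such that
\begin{enumerate}
\item $F_0$ is dynamically coherent, and its bundles $E^c$, $E^{cs}$, $E^{cu}$ are uniquely integrable;
\item $F_\epsilon\in\mathcal V$ for every $\epsilon\ne0$;
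\item for $g\in\mathcal V$, no foliation is tangent to $E^c_g$, $E^{cs}_g$ or $E^{cu}_g$.
\end{enumerate}
\end{theorem}

In both theorems, the foliations that we exclude are not assumed to be invariant.

\subsection{Idea of the construction}
We take two things from \cite{hhu}. One is the way partial hyperbolicity is obtained. Between a repeller and an attractor, it suffices to make the bundles coming from the past transverse to those coming from the future. This is forced by a shear whose profile is monotone along a north-south dynamics. The other is the way coherence fails. The center curves are described by a series that solves a twisted cohomological equation. Because the series converges, they reach an invariant set in finite length and form cusps there.

Our plan is to place such a series at its threshold of convergence. In the first example a center curve winds towards a closed center leaf, on which the dynamics is a circle map $m_s$. Its length is comparable to $\sum_n|m_s^{-n}(I)|$, where $I$ is an interval of the form $[w,m_s(w)]$. The sum is finite when $m_s$ has a fixed point, which is a closed condition. In the second example the twist in the cohomological equation comes from a slow drift around the base of a surface bundle. The series diverges if there is no drift, and converges if the drift never vanishes, which is an open condition.

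The underlying models have precedents. The first is a variant of the non-transitive examples of Bonatti, K. Parwani and Potrie \cite{bpp} and of Bonatti and J. Zhang \cite{bz}, which combine a flow with a Dehn twist along a transverse torus. The second uses geodesic flows along a path of hyperbolic metrics, as in \cite{bghp}. The slowly drifting flows that we use have return maps of the kind shown to be non-coherent in \cite{bghp,bffp}. What we add is that these flows have a coherent limit on a fixed $4$-manifold, together with a direct proof of robust non-integrability in that dimension.

\section{Two examples}

The first three subsections prove Theorem \ref{teo.closed}. The last one introduces the diffeomorphism $F_0$ of Theorem \ref{teo.open}.

\subsection{A repeller and an attractor}
We use a special case of a realization theorem for hyperbolic attractors.

\begin{theorem}[B\'eguin, Bonatti, Yu \cite{bby}]
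Let $\mathcal G$ be the foliation of $\T^2$ obtained by suspending a north-south map of the circle. There is a compact $3$-manifold bounded by a torus, with an inward pointing vector field, whose maximal invariant set is a transitive hyperbolic attractor with one-dimensional strong bundles, and whose weak stable foliation meets the boundary in a foliation homeomorphic to $\mathcal G$. Each closed leaf of the latter is the trace of a free separatrix, that is, of a component of $W^s(\gamma)\setminus\gamma$ that misses the attractor, where $\gamma$ is a periodic orbit.
\end{theorem}

By structural stability the vector field can be taken $C^\infty$. Attaching an infinite collar gives a complete flow $\phi^+$ on the basin $B^+$ of an attractor $\Lambda^+$. A second copy, with time reversed, gives a flow $\phi^-$ on the basin $B^-$ of a repeller $\Lambda^-$. The weak stable bundle $E^{cs}$ on $B^+$ and the weak unstable bundle $E^{cu}$ on $B^-$ have codimension one, so they are $C^1$ by the section theorem of \cite{hps}. Their traces on the transverse tori have no Reeb annuli, so they are suspensions.

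Write $B^+\setminus\Lambda^+=\T^2\times\R$, with coordinates $(X,Y,T)$ in which the flow is $\partial_T$ and
$$E^{cs}=\ker(dX-q\,dY),\qquad q=q(X,Y).$$

\begin{lemma}\label{coordinates}
Given $\kappa>0$, the smooth coordinates $(X,Y)$ can be chosen so that $|q|<\kappa$, $q>0$ for $\frac18\le X\le\frac38$, and the two closed leaves are homotopic to $\{X=0\}$.
\end{lemma}

\begin{proof}
Start with coordinates in which the closed leaves are $X=0$ and $X=\frac12$, the first being repelling for the flow $\Phi^r$ of $\partial_Y+q\partial_X$. On the universal cover put $X_n=\frac1n\int_0^nX\circ\Phi^r\,dr$, with $n$ a positive integer. Then $(X_n,Y)$ are $C^1$ coordinates on $\T^2$, and the new slope is $(X\circ\Phi^n-X)/n$. Its absolute value is at most $1/2n$, and it is positive on $\{0<X<\frac12\}=\{0<X_n<\frac12\}$. Take $n$ large and approximate $X_n$ in the $C^1$ topology by a smooth function.
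\end{proof}

Similarly, write $B^-\setminus\Lambda^-=\T^2\times\R$, with coordinates $(x,y,t)$ in which the flow is $\partial_t$ and $E^{cu}$ is spanned by $\partial_t$ and
$$W=\partial_x+p(x,y)\,\partial_y.$$
We arrange that the closed orbits of $W$ are $y=0$, which is repelling, and $y=\frac12$, which is attracting. The cylinders $C_0=\{y=0\}$ and $C_1=\{y=\frac12\}$ are free unstable separatrices of periodic orbits $\gamma_0$ and $\gamma_1$. By transitivity, $W^u(\gamma_i)\setminus\gamma_i$ also has a component that meets $\Lambda^-$. Hence $\gamma_0\neq\gamma_1$, and each $W^u(\gamma_i)$ is an annulus. Rescale time so that $\gamma_0$ has period $1$, and let $P$ be the period of $\gamma_1$.

The holonomy of the weak unstable foliation along $\gamma_i$ is a contraction. So, as $x$ increases, we turn against $\gamma_0$ on $C_0$ and with $\gamma_1$ on $C_1$. After adding a function of $(x,y)$ to $t$, the asymptotic phase is therefore
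$$w=t-x\pmod 1\ \text{ on }C_0,\qquad t+Px\pmod P\ \text{ on }C_1.$$
Its level sets are the strong unstable leaves of the flow.

Extend the phase $w$ smoothly from the local unstable manifold of $\gamma_0$ to a neighborhood of $\gamma_0$. Let $\chi$ be a cutoff function supported in that neighborhood, equal to $1$ near $\gamma_0$, and vanishing on $\overline{C_1}$ and on $\{t\ge-1\}$. On $B^-$ define
\begin{equation}\label{def.f}
f_s(z)=\phi^-_{u_s(z)}(z),\qquad u_s=1+\chi\cdot(s+\delta\sin^2\pi w),
\end{equation}
where $\delta>0$ is small and $|s|<\delta$. This is a small perturbation of $\phi_1^-$ that preserves every flow line. Thus $\Lambda^-$ is a partially hyperbolic repeller, whose center direction is that of the flow, and $E^{cu}$ is still invariant. The strong unstable bundle $E^u\subset E^{cu}$ of $f_s$ is continuous on $B^-$ and transverse to the flow. For $t\ge0$ it is spanned by
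$$W+a\,\partial_t,$$
where $a=a(x,y,t)$ is continuous and $1$-periodic in $t$. We extend $a$ periodically. On $C_1$ we have $a=-P$.

On $C_0$ the unstable leaves can be described exactly. In the covering plane with coordinates $(x,t)$, choose the lift $\tilde f_s(x,t)=(x+1,t+u_s)$, and regard $w=t-x$ as real valued. For $t\ge0$ this lift preserves $w$. For very negative $t$ we have $w\circ\tilde f_s=m_s\circ w$, where
$$m_s(w)=w+s+\delta\sin^2\pi w.$$
Let $\hat w$ be the smooth function that equals $w$ for very negative $t$ and satisfies
\begin{equation}\label{semiconjugacy}
\hat w\circ\tilde f_s=m_s\circ\hat w.
\end{equation}
Its level sets are the unstable leaves of $f_s$.

For $t\ge0$, let $V$ be the vector field tangent to these leaves with $dt(V)=1$. We extend it to a $\Z^2$-periodic field on the plane and denote its flow by $V^r$. As $\delta\to0$, it tends to $\partial_x+\partial_t$ in the $C^\infty$ topology. If $t(z)\ge0$, the points $V^1(z)$ and $\tilde f_s(z)$ lie on the same line $t=\mathrm{const}$, and $\hat w$ increases with $w$ on that line. By \eqref{semiconjugacy},
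\begin{equation}\label{sign}
w(z)-w(V^1z)\quad\text{has the sign of}\quad m_s(\hat w(z))-\hat w(z).
\end{equation}

\subsection{The partially hyperbolic splitting}
Let $G$ be a diffeomorphism from $B^-\setminus\Lambda^-$ to $B^+\setminus\Lambda^+$ that conjugates $t\mapsto t+1$ to $T\mapsto T+1$. Then $M=B^-\cup_GB^+$ is a closed manifold, and $f_s$ extends to $M$ by $\phi^+_1$. Every orbit in $O=M\setminus(\Lambda^-\cup\Lambda^+)$ goes from $\Lambda^-$ to $\Lambda^+$.

We have the invariant bundles $E^u\subset E^{cu}$ on $M\setminus\Lambda^+$. We also have invariant bundles $E^s\subset E^{cs}$ on $M\setminus\Lambda^-$. They are those of $\phi^+$ on $\Lambda^+\cup\{t\ge0\}$, and are obtained by backward iteration elsewhere. Both $E^{cu}$ and $E^{cs}$ are $C^1$ and integrable on these domains. The next criterion is the one used in \cite{hhu,bpp}.

\begin{lemma}\label{criterion}
If $E^u\oplus E^{cs}=E^s\oplus E^{cu}=TM$ on $\{t\ge0\}$, then $f_s$ is partially hyperbolic.
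\end{lemma}

\begin{proof}
On a compact fundamental domain, the angle between $E^u$ and $E^{cs}$ is bounded below. By domination near $\Lambda^+$, the forward images of $E^u$ converge uniformly to the unstable bundle of $\Lambda^+$. So $E^u$ extends continuously to $M$, and the same holds for the other three bundles. Put $E^c=E^{cs}\cap E^{cu}$. Orbits spend a uniformly bounded time outside any neighborhood of $\Lambda^-\cup\Lambda^+$. Hence \eqref{ph} holds for an iterate, and then for $f_s$ in an adapted metric \cite{gou}.
\end{proof}

We construct $G$ for $s=0$. Define
$$\Psi(x,t)=\mathrm{const}-\int_0^1w\circ V^r(x,t)\,dr.$$
It differs from $x-t$ by a $\Z^2$-periodic function. Fix $\delta$ so small that $|\Psi_x-1|<\frac14$ and $|\Psi_t+1|<\frac14$. By \eqref{sign},
$$V\Psi=w-w\circ V^1\ge0.$$
Equality holds only on the closed orbit of $V$ in $\R^2/\Z^2$ that corresponds to $\hat w\in\Z$. On this orbit $\Psi$ is constant modulo $1$, and we normalize that value to be $\frac14$.

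Now choose $\kappa<\frac14$ with $\kappa\max|p|<\frac14$, and so small that $V\Psi>\kappa$ whenever $\Psi\notin(\frac18,\frac38)$ modulo $1$. Take coordinates on $B^+$ as in Lemma \ref{coordinates}, and set
$$G_0(x,y,t)=(\Psi(x,t),\,y-t,\,t).$$
This diffeomorphism commutes with the unit translation of the last coordinate. The form
$$\omega=G_0^*(dX-q\,dY)=d\Psi-q\,(dy-dt)$$
is periodic in $t$. Our choices give
\begin{equation}\label{omega}
\begin{gathered}
\omega(\partial_t)=\Psi_t+q<-\tfrac12,\qquad \omega(W)=\Psi_x-pq>\tfrac12,\\
\omega(V)=V\Psi+q>0\quad\text{on }C_0.
\end{gathered}
\end{equation}
So $G_0$ makes $E^u$ transverse to $E^{cs}$ along $C_0$ and $C_1$. A monotone shear will take care of the region between them. Given $b:\T^2\to\R$, put
$$G(x,y,t)=G_0(x,y,t-b(x,y)).$$

\begin{lemma}\label{shear}
There is a smooth function $b$, vanishing near $y=0$ and with $Wb\ge0$, such that $DG(E^u)$ is transverse to $E^{cs}$ for $t\ge0$.
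\end{lemma}

\begin{proof}
Consider the continuous function on $\T^4$ given by
$$J(x,y,t,r)=\omega_{(x,y,t-r)}\big(W+a(x,y,t)\,\partial_t\big).$$
The shear sends $W+a\partial_t$ to $W+(a-Wb)\partial_t$. By \eqref{omega}, it is enough to have $Wb\ge0$ and
\begin{equation}\label{goal}
J(x,y,t,b(x,y))+\tfrac12Wb>0.
\end{equation}
There is $\zeta>0$ such that $J>0$ in two cases. One is $|y|,|r|\le\zeta$, by the last inequality in \eqref{omega}. The other is $|y-\frac12|\le\zeta$ with $r$ arbitrary, because $a<0$ there.

All non-closed orbits of $W$ go from $y=0$ to $y=\frac12$. So there is a smooth Lyapunov function $L$ on $\T^2$ with $L<0$ on $y=0$, $L>1$ on $y=\frac12$, $WL>0$ on $\{0\le L\le1\}$, and
$$\{L\le\tfrac13\}\subset\{|y|\le\zeta\},\qquad\{L\ge\tfrac23\}\subset\{|y-\tfrac12|\le\zeta\}.$$
Choose $R$ with $R\cdot WL>2\max|J|$ on $\{0\le L\le1\}$. Take a smooth non-decreasing function $h$ that vanishes on $(-\infty,0]$ and is constant on $[1,\infty)$. We require that, for some $\sigma\in(0,\frac13)$, $h(\sigma)\le\zeta$ and $h'=R$ on $[\sigma,\frac23]$.

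Put $b=h\circ L$. Where $L\le\sigma$ or $L\ge\frac23$, the first term in \eqref{goal} is positive. Elsewhere the second term exceeds $\max|J|$.
\end{proof}

To obtain the other transversality, we speed up $\phi^+$ by a large factor $k$ and rescale $T$ so that the flow is still $\partial_T$. We keep the same formula for $G$. The function $q$ does not change, while $E^s$ is now spanned by
\begin{equation}\label{stable}
\partial_Y+q\,\partial_X+k^{-1}a^+(X,Y)\,\partial_T,
\end{equation}
with $a^+$ independent of $k$. The shear preserves $E^{cu}=\ker(dy-p\,dx)$, and
$$(dy-p\,dx)\big(DG_0^{-1}(\partial_Y+q\,\partial_X)\big)=1-pq/\Psi_x>0.$$
Hence $E^s$ is transverse to $E^{cu}$ for large $k$. By Lemma \ref{criterion}, $f_0$ is partially hyperbolic. So is $f_s$ for small $|s|$, with the same gluing map.

On $\{t\ge0\}$ the center bundle does not depend on $s$. By \eqref{omega}, $E^{cu}\cap\ker\omega$ is spanned by $W+c\,\partial_t$ for a positive periodic function $c$. This has the following consequences on $\{t\ge0\}$.
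\begin{itemize}
\item[(a)] In the coordinates of $B^-$, the slope $dt/dx$ of $E^c$ is positive and bounded, since $Wb\ge0$.
\item[(b)] In the coordinates of $B^+$, we have $|dY|\le C|dT|$ on $E^c$, with $C$ independent of $k$. We take $k>2C\max|a^+|$.
\item[(c)] The center curves in $C_0$ are the preimages of the leaves of $dX=q\,dY$ under $(x,t)\mapsto(\Psi,-t)$. So $x-t$ is bounded along each of them. The two closed leaves give two distinct center curves $c_1,c_2$, whose lifts are invariant under $\tilde f_s$.
\end{itemize}

\subsection{A non-dynamically coherent limit}

\begin{proof}[Proof of Theorem \ref{teo.closed}(2)]
Extend $c_1$ and $c_2$ to all negative $t$ by backward iteration. They are transverse to $E^u$, so $\hat w$ is strictly monotone along their lifts. If $z$ is a point of such a lift, then \eqref{semiconjugacy} gives $m_s(\hat w(z))\neq\hat w(z)$. For $s=0$ this means that
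$$m_s(\hat w(z))>\hat w(z),$$
and by continuity the same holds for small $|s|$.

For $-\delta<s\le0$, the set $\{w:m_s(w)>w\}$ is, modulo $1$, a single open interval. Backward orbits in this interval decrease to its left endpoint $w_*$. Therefore both $c_1$ and $c_2$ converge to the point $o\in\gamma_0$ of phase $w_*$, and both do so from the side $w>w_*$. They form a cusp at $o$.

Let $D$ be a small disc around $o$ in $W^u(\gamma_0)$. A foliation tangent to $E^{cs}$ would be transverse to $D$, and would induce on $D$ a foliation tangent to $E^c$. A foliation tangent to $E^c$ would also restrict to $D$, because $E^{cu}$ is uniquely integrable on $B^-$. Near $o$, the leaves of the induced foliation are disjoint graphs over the coordinate $w$. Since $E^c$ is $C^1$ on $O$, the ends of $c_1$ and $c_2$ lie in two different graphs. Both graphs contain $o$, a contradiction.
\end{proof}

For $s>0$ the cusp disappears.

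\begin{lemma}\label{complete}
If $s>0$ is small, every maximal center curve in $O$ has infinite length in both directions.
\end{lemma}

\begin{proof}
Otherwise some center curve $\ell\subset O$ of finite length converges to a point $z\in\Lambda^-\cup\Lambda^+$.

Suppose that $z\in\Lambda^+$. The end of $\ell$ lies in the weak stable plaque of $z$. Sliding it along short flow segments gives a path $\ell'\subset O$ in the strong stable leaf of $z$. The two paths have the same coordinates $(X,Y)$, and their $T$-coordinates differ by a bounded amount. By (b) and \eqref{stable}, the increment of $T$ along $\ell'$ is at most half of its increment along $\ell$. This is impossible, because $T\to+\infty$ along $\ell$.

Suppose that $z\in\Lambda^-$. Replace $t$ by the coordinate $\theta$ that equals $t$ for $t\ge0$ and satisfies $\theta\circ f_s=\theta+1$. In the coordinates $(x,y,\theta)$, the bundles $E^c$ and $E^u$ are periodic, and their descriptions for $t\ge0$ apply everywhere. As before, we slide the end of $\ell$ to a path $\ell'$ in the unstable leaf of $z$. The two paths have the same coordinates $(x,y)$, and their $\theta$-coordinates differ by at most $1$.

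Along $\ell$ we have $\theta\to-\infty$, hence $x\to-\infty$ by (a). The paths cannot lie in $C_1$, where the slope of $E^u$ is negative. Therefore they accumulate on $C_0$. Translate both by integer vectors in $(x,\theta)$ and take a limit. We obtain a complete center curve and a complete orbit of $V$, in the plane covering $C_0$, that stay at bounded distance from each other. On the first, $x-\theta$ is bounded by (c). On the second it is unbounded by \eqref{sign}, since $m_s(w)>w$ for all $w$ and $V$ is periodic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.closed}(1)]
Consider the foliation of $M\setminus\Lambda^-$ tangent to $E^{cs}$. Through each point of this set passes a complete center curve that stays in the set. On $O$ this is Lemma \ref{complete}, and on $\Lambda^+$ we take a flow line. The stable leaves through this curve also avoid $\Lambda^-$. So each leaf contains a disc of uniform radius around each of its points, and is complete.

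The repeller $\Lambda^-$ is itself a union of complete weak stable leaves of $\phi^-$, which are tangent to $E^{cs}$. We thus have an invariant partition of $M$ into complete surfaces tangent to a continuous plane field. In a small box, these surfaces are disjoint, uniformly Lipschitz graphs that fill the box. Hence they form a foliation. The same argument applies to $E^{cu}$, with $\Lambda^+$ in place of $\Lambda^-$.
\end{proof}

\subsection{A dynamically coherent example in dimension four}\label{sub.four}
Let $S$ be a closed oriented surface of genus at least two. Let $\varphi$ be an orientation preserving $C^\infty$ diffeomorphism of $S$ that is topologically conjugate to a pseudo-Anosov map, with dilatation $\lambda>1$. Such diffeomorphisms exist by \cite{gk}. The space of hyperbolic metrics on $S$ is connected, so there is a smooth family $(\mu_\tau)_{\tau\in\R}$ of them with $\mu_{\tau+1}=\varphi^*\mu_\tau$. Put
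$$N=\{(v,\tau)\in TS\times\R:\ |v|_{\mu_\tau}=1\}\big/\,(v,\tau+1)\sim(D\varphi\,v,\tau).$$
Let $Z$ be the vector field on $N$ that generates the geodesic flow of $\mu_\tau$ on each fiber $\tau=\mathrm{const}$.

The field $Z$ preserves the product of $d\tau$ with the Liouville volume of the fibers. Any vector field $Z'$ with $d\tau(Z')=1$ has divergence of mean zero on each fiber, because the fibers have equal volumes. After subtracting a fiberwise gradient, we may assume that $Z'$ is divergence free. We define $F_\epsilon$ as the time-one map of $Z+\epsilon Z'$, and write $F=F_0$.

The strong bundles $E^s$ and $E^u$ of the geodesic flows span a hyperbolic subbundle of $TN/\R Z$, and $DF$ acts trivially on the one-dimensional quotient. So this subbundle has a unique continuous invariant complement. Let $E^c$ be its preimage in $TN$. Since $DF$ preserves $Z$ and $d\tau$,
\begin{equation}\label{linear}
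\|DF^n|_{E^c}\|=O(|n|)\qquad\text{as }|n|\to\infty.
\end{equation}
Thus $F$ is partially hyperbolic, and so is $F_\epsilon$ for small $|\epsilon|$.

Let $\tilde S$ be the universal cover of $S$, and let $\tilde N\subset T\tilde S\times\R$ be the corresponding cover of $N$. The metrics $\mu_\tau$ are mutually bi-Lipschitz, so they have a common circle at infinity $\partial\tilde S$. For $z=(v,\tau)\in\tilde N$, let $\xi^\pm(z)$ be the endpoints of the $\mu_\tau$-geodesic tangent to $v$. By the Morse lemma, they depend continuously on $z$.

\begin{proof}[Proof of Theorem \ref{teo.open}(1)]
Let $\ell$ be a compact path in $\tilde N$ tangent to $E^{cs}$. By \eqref{linear}, it can be cut into $O(n)$ pieces whose images under $F^n$ have length at most $1$. The rays defined by the points of $\ell$ are uniform quasi-geodesics of $\mu_0$ that start in a compact set. Two rays from the same piece are at bounded distance at time $n$. So their endpoints are at distance $O(e^{-cn})$ in a fixed visual metric, for some $c>0$. Hence $\xi^+(\ell)$ has diameter $O(ne^{-cn})$ for every $n$, and $\xi^+$ is constant on $\ell$.

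Each level set of $\xi^+$ is a continuous section of the circle bundle $\tilde N\to\tilde S\times\R$, and $E^{cs}$ is transverse to the circles. By Peano's theorem, coordinate lines in the base have lifts tangent to $E^{cs}$, and these stay in level sets. Therefore the sections are $C^1$ and tangent to $E^{cs}$. They project to an invariant foliation of $N$. The same holds for $\xi^-$ and $E^{cu}$. Finally, a curve tangent to $E^c$ lies in a level set of $(\xi^-,\xi^+)$.
\end{proof}

\section{Robust non-integrability and some conclusions}

\subsection{Robustness}
We keep the notation of Subsection \ref{sub.four}. If $g$ is close to $F$, we also write $g$ for its lift to $\tilde N$ that is close to the time-one map of $Z$. Its {\em drift}
$$\Delta_g=\tau\circ g-\tau$$
is a continuous function on $N$. Since $\Delta_{F_\epsilon}=\epsilon$, the next statement completes the proof of Theorem \ref{teo.open}.

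\begin{theorem}\label{teo.drift}
There is a $C^1$-neighborhood $\mathcal U$ of $F$ such that, if $g\in\mathcal U$ and $\Delta_g$ has no zeros, then no foliation is tangent to $E^c_g$, $E_g^{cs}$ or $E_g^{cu}$.
\end{theorem}

For $\xi\in\partial\tilde S$ and $z=(v,\tau)\in\tilde N$, let $\alpha_\xi(z)\in\R/2\pi\Z$ be the $\mu_\tau$-angle from $v$ to the ray that ends at $\xi$. We represent it in $(-\pi,\pi]$. This function of $(z,\xi)$ is continuous and invariant under the deck group, which acts cocompactly on $\tilde N$. So the family $(\alpha_\xi)$ is uniformly equicontinuous. Along the geodesic flow we have $\dot\alpha_\xi=\sin\alpha_\xi$. Hence $\alpha_\xi\circ F=\nu\circ\alpha_\xi$, where $\nu$ is the north-south map given by
$$\tan(\nu(\alpha)/2)=e\tan(\alpha/2).$$

Fix $K>\|DF\|$. If $\alpha_\xi(z)=0$, then along the unstable horocycle of $z$ the angle $\alpha_\xi$ is strictly monotone and never equals $\pi$. Unstable arcs of bounded length depend continuously on the diffeomorphism. So, by equicontinuity, we can choose first $\eta\in(0,\frac1{10})$ and then $\mathcal U$ such that the following hold for all $g\in\mathcal U$ and all $\xi$.
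\begin{itemize}
\item[(P1)] $\|Dg\|<K$, $|\Delta_g|<1$, and $\alpha_\xi\circ g$ is within $\eta/2$ of $\nu\circ\alpha_\xi$.
\item[(P2)] Suppose that $|\alpha_\xi(z)|\le2\eta$. Then $\alpha_\xi\neq\pi$ on the $g$-unstable arc of radius $1$ centered at $z$. At the points of this arc whose distance from $z$ along the arc is at least $1/K$, we have $|\alpha_\xi|>2\eta$, with opposite signs on the two sides of $z$.
\end{itemize}

We first attach a point at infinity to every complete integral manifold.

\begin{lemma}\label{endpoint}
If $\mathcal U$ is small enough, the following holds for $g\in\mathcal U$. Let $\mathcal L\subset\tilde N$ be a complete connected immersed integral manifold of $E^c_g$ or of $E^{cs}_g$. Then there is a unique $\xi=\xi(\mathcal L)$ such that $|\alpha_\xi|\le1$ on $\mathcal L$. Moreover, $|\alpha_\xi|\le\eta$ on $\mathcal L$, and $\xi(g\mathcal L)=\xi(\mathcal L)$.
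\end{lemma}

\begin{proof}
Consider a complete curve in a fiber $\tau=\mathrm{const}$ whose velocity is uniformly close to $Z$. Along it, all the angles $\alpha_\xi$ solve one non-autonomous equation on the circle, which is $C^1$-close to $\dot\alpha=\sin\alpha$. This equation is expanding on $[-1,1]$, and points away from $0$ on $\eta\le|\alpha|\le1$. So exactly one $\xi$ satisfies $|\alpha_\xi|\le1$ along the whole curve, and it satisfies $|\alpha_\xi|\le\eta$. The projection of the curve to $\tilde S$ converges to $\xi$ in positive time.

The gradient of $\tau$ on the complete manifold $\mathcal L$ is bounded below. Hence the levels $\mathcal L_\tau$ are nonempty and connected, and the Hausdorff distance between $\mathcal L_\tau$ and $\mathcal L_{\tau'}$ is $O(|\tau-\tau'|)$. We claim that for each level there is a unique $\xi_\tau$ with $|\alpha_{\xi_\tau}|\le1$ on $\mathcal L_\tau$, and that $|\alpha_{\xi_\tau}|\le\eta$ there. In the case of $E^c_g$, the level is a curve of the kind just considered.

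In the case of $E^{cs}_g$, the level is a complete surface almost tangent to the weak stable bundle of the geodesic flow. It is uniformly transverse to the circles, so it covers $\tilde S$. It is therefore the graph of a $C^1$ unit vector field $\sigma$ on $(\tilde S,\mu_\tau)$, with $\nabla_\sigma\sigma$ close to $0$ and $\operatorname{div}\sigma$ close to $-1$. The orbits of $\sigma$ lift to curves of the kind just considered. When a vector is transported by the flow of $\sigma$, its normal component decays exponentially, and bounds the derivative of its tangential component. So the flow has uniformly bounded derivative in positive time. Any two orbits thus stay at bounded distance and have the same endpoint. This proves the claim.

By equicontinuity, $|\alpha_{\xi_\tau}|\le1$ on $\mathcal L_{\tau'}$ when $\tau'$ is close to $\tau$. So $\xi_\tau$ does not depend on $\tau$. Finally, (P1) gives $|\alpha_{\xi(\mathcal L)}|\le1$ on $g\mathcal L$, and uniqueness gives $\xi(g\mathcal L)=\xi(\mathcal L)$.
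\end{proof}

For $F$, no forward orbit keeps pointing near two different points at infinity. With a drift this does happen.

\begin{lemma}\label{merging}
If $g\in\mathcal U$ and $\Delta_g$ has no zeros, then there are $z\in\tilde N$ and $\xi_1\ne\xi_2$ such that $|\alpha_{\xi_i}(g^nz)|\le2\eta$ for $i=1,2$ and all $n\ge0$.
\end{lemma}

\begin{proof}
Assume that $\Delta_g>0$. Then the twisted cohomological equation
$$\beta-\lambda^{-\Delta_g}\,\beta\circ g=1$$
has the bounded solution
\begin{equation}\label{beta}
\beta=\sum_{n=0}^\infty\lambda^{-(\tau\circ g^n-\tau)}.
\end{equation}

Consider the singular flat structure of $\varphi$, with the horizontal direction expanded. Let $\rho_\tau$ be the flat metric on $\tilde S$ obtained by multiplying horizontal lengths by $\lambda^\tau$ and vertical lengths by $\lambda^{-\tau}$. Then $\rho_{\tau+1}=\varphi^*\rho_\tau$. So the identity is a quasi-isometry between $\rho_\tau$ and $\mu_\tau$, with constants independent of $\tau$. Below, $C$ denotes constants that are independent of $\tau$, $n$ and $z$.

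Take three horizontal separatrices $R_0,R_1,R_2$ that start at a singular point $o\in\tilde S$. They are infinite rays, and any two of them form a geodesic for every $\rho_\tau$. Their endpoints $\xi_0,\xi_1,\xi_2$ are thus distinct. Parametrize $R_0\cup R_1$ by signed $\rho_0$-distance $r$ from $o$, positive on $R_0$.

In the fiber $\tau=0$, choose a vector tangent to the geodesic from $\xi_0$ to $\xi_1$, based very far towards $\xi_0$. Its unstable horocycle contains an arc of bounded length on which $\alpha_{\xi_0}=\pi$ and $\alpha_{\xi_1}$ runs through $[-\eta,\eta]$. By (P1), the angle $\alpha_{\xi_0}$ stays within $\eta$ of $\pi$ on all forward images of this arc. Also by (P1), if $\alpha_{\xi_1}$ runs through $[-\eta,\eta]$ on an arc, then it does so on a subarc of the image. Taking nested subarcs, we find a point $z$ with
$$|\alpha_{\xi_1}(g^nz)|\le\eta\qquad\text{for all }n\ge0.$$

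Let $p_n\in\tilde S$ be the base point of $g^nz$, and put $\tau_n=\tau(g^nz)$. Seen from $p_n$, the points $\xi_0$ and $\xi_1$ are almost opposite. By the Morse lemma, $p_n$ is within $\mu_{\tau_n}$-distance $C$ of a point of $R_0\cup R_1$. Let $r_n$ be the parameter of that point. Since $g$ moves points by a bounded amount,
$$\lambda^{\tau_n}|r_{n+1}-r_n|\le C.$$
Summing and using \eqref{beta}, we get
$$r_n\ge r_0-C\max\beta\qquad\text{for all }n\ge0.$$

We can take $r_0$ as large as we wish, and $\tau_n\ge0$. So each $p_n$ lies near $R_0$, at a $\mu_{\tau_n}$-distance from $o$ that is as large as we wish, uniformly in $n$. By the Morse lemma again, the rays from $p_n$ to $\xi_1$ and to $\xi_2$ both pass within distance $C$ of $o$. If $r_0$ is large enough, the angle between them is therefore at most $\eta$, as required.

If $\Delta_g<0$, use vertical separatrices and replace $\tau$ by $-\tau$.
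\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.drift}]
Suppose that a foliation is tangent to $E^c_g$ or to $E^{cs}_g$, and lift it to $\tilde N$. Its leaves $\mathcal L(y)$ are complete. Put $H(y)=\xi(\mathcal L(y))$. Applying Lemma \ref{endpoint} to the manifolds $g^n\mathcal L(y)$ gives
\begin{equation}\label{shadow}
|\alpha_{H(y)}(g^ny)|\le\eta\qquad\text{for all }y\in\tilde N,\ n\ge0.
\end{equation}
The map $H$ is continuous. Indeed, suppose that $y_j\to y$ and $H(y_j)\to\xi$. Every point of $\mathcal L(y)$ is a limit of points of the leaves $\mathcal L(y_j)$. So $|\alpha_\xi|\le\eta$ on $\mathcal L(y)$, and $\xi=H(y)$.

Take $z,\xi_1,\xi_2$ from Lemma \ref{merging}, and let $I$ be the $g$-unstable arc of radius $1$ centered at $z$. By (P2) and \eqref{shadow}, the real function
$$y\mapsto\alpha_{\xi_i}(y)-\alpha_{H(y)}(y)$$
is continuous on $I$ and has opposite signs at its ends. At a zero $y_i$ we have $H(y_i)=\xi_i$.

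Suppose that $y_i\ne z$. Then, for some $n\ge0$, the unstable distance between $g^ny_i$ and $g^nz$ lies in $[1/K,1]$. Property (P2) gives $|\alpha_{\xi_i}(g^ny_i)|>2\eta$, contrary to \eqref{shadow}. Hence $y_1=y_2=z$, and $\xi_1=H(z)=\xi_2$. This is a contradiction.

Finally, the flip $\iota(v,\tau)=(-v,\tau)$ conjugates $F$ to $F^{-1}$, and the drift of $\iota g^{-1}\iota$ has no zeros. After shrinking $\mathcal U$, we apply what we have proved to this map. This excludes foliations tangent to $E^{cu}_g$.
\end{proof}

In particular, the center foliation of $F$ is normally hyperbolic but does not persist. Its leaves are nevertheless the only complete integral manifolds of $E^c$, and by \eqref{linear} the dynamics along them has only linear growth. So plaque expansiveness cannot be dropped from Theorem \ref{teo.hps}, nor replaced by unique integrability and center bunching.

\subsection{Connected components}
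Taking products carries both phenomena to higher dimensions.

\begin{theorem}
Let $1\le r\le\infty$. Among $C^r$ partially hyperbolic diffeomorphisms, dynamical coherence fails to be closed on some closed manifold of each dimension $d\ge3$, and fails to be open on some closed manifold of each dimension $d\ge4$. Question \ref{q.potrie} has an affirmative answer in every dimension $d\ge3$.
\end{theorem}

\begin{proof}
Multiply the families $f_s$ and $F_\epsilon$ by the identity of a torus, and add the new directions to the center bundle. Coherent maps remain coherent. Conversely, a foliation tangent to the center-stable bundle of the product is transverse to the slices parallel to the first factor. It induces on them a foliation tangent to the original center-stable bundle. So the non-coherent members of the two families remain non-coherent.
\end{proof}

The diffeomorphisms $f_s$ are not transitive, and the center bundle of $F$ is two-dimensional. Our constructions do not decide whether coherence is closed among transitive partially hyperbolic diffeomorphisms of $3$-manifolds, or whether it is open when the center is one-dimensional.

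\end{document}
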